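\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Mass generation for $O(N)$-symmetric $P(\phi)_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $O(N)$-symmetric $P(\phi)_2$ field theory with $N\geq3$ has an exponentially decaying two-point function, at all couplings and uniformly in the ultraviolet cutoff and the volume. The same holds for all observables with vanishing $O(N)$ average. For $|\phi|^4_2$ with three or four components we obtain a full mass gap. This extends the recent solution of Polyakov's conjecture for lattice spins to continuum fields. The proof is a Peierls argument for the random walk representation. Its analytic input comes from the method of Chandra, Gunaratnam, and Weber \cite{CGW}, in which variational bounds on free energies are localised by chessboard estimates.
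\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the decay of correlations of fields $\phi:\R^2\to\R^N$ with formal law
\begin{equation}\label{eq:formal}
d\nu(\phi)\propto\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac12|\phi|^2+\wick{P(|\phi|^2)}\,dx\Big)\prod_x d\phi(x).
\end{equation}
Here $P$ is a real polynomial of degree at least two with positive leading coefficient, and the colons denote Wick ordering. We normalise $P(0)=0$. We also fix $\beta\geq2$ so that all coefficients of $P$ are at most $\beta$ in modulus and the leading one is at least $1/\beta$. The main example is the linear sigma model with potential $\beta^{-1}(|\phi|^2-\beta)^2$ and $\beta$ large.

When $P$ is small, the cluster expansion gives a mass gap \cite{GJS74}. When the potential has a deep sphere of minima, the classical theory has $N-1$ massless modes. The symmetry cannot break in two dimensions \cite{Col73}, but this does not determine the rate of decay. Polyakov \cite{Pol75} predicted that for $N\geq3$ the would-be Goldstone modes always acquire a mass. For fields, rigorous results in this direction have needed $N$ large: see \cite{Kop99} for a model with an ultraviolet cutoff, and \cite{SSZZ22} for the limit $N\to\infty$.

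For unit spins on $\Z^2$, the power law of McBryan and Spencer \cite{MS77} was long the best upper bound at low temperature. Exponential decay for all $N\geq3$ and all positive temperatures was proved this year in \cite{OAI26a}, uniformly over bounded ferromagnetic couplings. See also Ding, Huang, and Yang \cite{DHY26} for the Heisenberg model, \cite{OAI26b} for the full gap and sharp mass bounds of the lattice $O(4)$ model, and \cite{Osh26} for the $\mathrm{RP}^2$ model.

These theorems do not cover \eqref{eq:formal}. On a lattice of spacing $\eps$, conditioning on $|\phi|$ produces a spin model with couplings $|\phi(u)||\phi(v)|$. These are unbounded, and their typical size $\log(1/\eps)$ diverges in the continuum limit. We know of no earlier proof of exponential decay at all couplings for any of the continuum models \eqref{eq:formal}.

Let $\la\cdot\ra$ denote expectation for the version of \eqref{eq:formal} on a torus $\T$ with lattice spacing $\eps$ and side $\Lambda$, both powers of $2$ (see Section \ref{sec:model}). A \emph{local polynomial} is a polynomial in finitely many variables $\phi^a(f)=\int\phi^af$, with $f$ bounded and compactly supported. We write $F_x$ for the translate of $F$ by $x$, and $\bar F(\phi)=\int_{O(N)}F(g\phi)\,dg$.

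\begin{thm}\label{thm:main}
Let $N\geq3$. For every $P$ there exist $m>0$ and $\eps_0>0$ with the following property. For all local polynomials $F,G$ there exists $C_{F,G}$ such that, for all $\eps\leq\eps_0$, all $\Lambda\geq64$, and all $x\in\T$,
\[
\big|\la F\,G_x\ra-\la\bar F\,\bar G_x\ra\big|\leq C_{F,G}\,e^{-m|x|}.
\]
In particular, $|\la\phi^a(f)\,\phi^b(f')_x\ra|\leq C_{f,f'}e^{-m|x|}$. One can take $m=\exp(-\beta^C)$, where $C$ depends only on $N$ and the degree of $P$.
\end{thm}
\begin{proof}
See Section \ref{sec:proofmain}.
\end{proof}

Our treatment of ultraviolet divergences follows the scheme of \cite{CGW}, where it was used to extend the contour bounds of \cite{GJS75} to $\phi^4_3$. A free energy on the whole torus is first bounded by the variational method of \cite{BD98,BG20}. Chessboard estimates then give bounds that are extensive in an arbitrary set of blocks, and these feed a Peierls sum. In \cite{CGW} the small factor per block comes from a potential barrier. Here it comes from the non-commutativity of $SO(3)$.

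The mechanism is that non-commuting local rotations make it almost free to twist a large annulus. We understand this to be the principle behind \cite{OAI26a}, and we claim no novelty for it on a fixed lattice. Section \ref{sec:annulus} gives a self-contained version, based on local Ward identities in the spirit of \cite{AS80}.

Two further ingredients are needed in the continuum. First, the variance of the Noether current diverges as $\eps\to0$. We correct the generators of local rotations by smoothing operators, so that their currents are controlled by Wick powers. Second, we must pass from annuli to exponential decay with estimates that are only available for the measure on the torus. We do this by using $\phi^1\phi^2$ to detect the passage of a path in the random walk representation. This step uses no monotonicity in boundary conditions, which is why $N$ and $P$ are arbitrary.

\subsection{Application to the mass gap}

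For the quartic model with three or four components, classical correlation inequalities extend the decay to invariant observables.

\begin{thm}\label{thm:full}
Let $N\in\{3,4\}$ and $P(y)=\lambda y^2-\sigma y$, with $\lambda>0$ and $\sigma\in\R$ arbitrary. In the setting of Theorem \ref{thm:main},
\[
\big|\la F\,G_x\ra-\la F\ra\la G\ra\big|\leq C_{F,G}\,e^{-m|x|/2}.
\]
\end{thm}

\begin{cor}\label{cor:gap}
Let $N\geq3$. The laws of $\phi$ are tight as random distributions. Let $\mathbf H$ be the Osterwalder--Schrader Hamiltonian of any limit point as $\eps\to0$ and $\Lambda\to\infty$. Then $\mathbf H\geq m$ on the orthogonal complement of the $O(N)$-invariant vectors. In the setting of Theorem \ref{thm:full}, the vacuum is unique and the spectrum of $\mathbf H$ lies in $\{0\}\cup[m/2,\infty)$.
\end{cor}
\begin{proof}[Proofs]
See Section \ref{sec:gap}.
\end{proof}

\begin{rem}
For general $P$ one expects critical points at which $\wick{|\phi|^2}$ becomes massless, so the term $\la\bar F\bar G_x\ra$ in Theorem \ref{thm:main} should be necessary. For quartic $P$ and $N\geq5$ a full gap is expected, but we do not prove it. Our value of $m$ is not sharp: for the linear sigma model the prediction is $\log m\sim-2\pi\beta/(N-2)$.
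\end{rem}

\subsection{Paper organisation}

Section \ref{sec:model} defines the measures and recalls their random walk representation. Section \ref{sec:peierls} proves Theorem \ref{thm:main}, assuming the moment bounds of Proposition \ref{prop:moments} and the contour bound of Proposition \ref{prop:contour}. Section \ref{sec:rot} deduces the contour bound from the moment bounds, which are proved in Section \ref{sec:uv}. Section \ref{sec:gap} treats the mass gap. Appendix \ref{app} contains the norms that we use.

\section{The model}\label{sec:model}

Let $\eps\leq1/8$ and $\Lambda\geq64$ be powers of $2$, and let $\T=(\eps\Z/\Lambda\Z)^2$. We write $\int=\eps^2\sum_\T$ and $(f,g)=\int f\cdot g$. Spatial distances are measured in the supremum norm, and test functions on $\R^2$ are periodised. A \emph{block} $\Box$ is the set of sites in $x+[0,1)^2$, where $x\in\Z_\Lambda^2=(\Z/\Lambda\Z)^2$. We put $\phi(\Box)=\int_\Box\phi$.

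Let $H=1-\Delta_\eps$, with $\Delta_\eps$ the nearest-neighbour Laplacian. A \emph{free field} is a centred Gaussian field with independent components of covariance $H^{-1}$. If $c_\eps$ is the variance of one component at a site, the Wick ordering of a polynomial $R$ on $\R^M$ is $\wick R=\exp(-\frac12c_\eps\Delta_{\R^M})R$. Define polynomials $P_M$ by $\wick{P(|\Phi|^2)}=P_M(|\Phi|^2)$ for $\Phi\in\R^M$. If $\chi$ is a scalar free field, integrating out one component gives
\begin{equation}\label{eq:wick}
\E P_{N+1}\big(y+\chi(u)^2\big)=P_N(y),\qquad y\geq0.
\end{equation}

Put $V(\phi)=\int P_N(|\phi|^2)$ and $S(\phi)=\frac12(\phi,H\phi)+V(\phi)$. The measure $\nu$ with expectation $\la\cdot\ra$ has density proportional to $e^{-S}$ on $(\R^N)^\T$. Its density with respect to the free field is $e^{-V}/Z$, and $Z\geq1$ by Jensen's inequality.

Let $d=2\deg P\geq4$. Throughout, $C$ denotes a constant depending only on $N$ and $d$, and $K$ denotes a constant of the form $\beta^C$. Both may change from line to line. Constants with subscripts may also depend on $P$. No constant depends on $\eps$ or $\Lambda$.

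We measure the field on a block by
\[
\cN_\Box(\phi)=1+\sum_{k=1}^{d-1}\sup_{|v|=1}\big\|\wick{(v\cdot\phi)^k}\big\|_{-,d/k}^{d/k},
\]
where $\|\cdot\|_{-,p}$ is the norm of slightly negative regularity on $\Box$ defined in Appendix \ref{app}. This quantity is invariant under $O(N)$ and under the reflections of $\Box$. By polarisation, every Wick monomial of degree $1\leq k<d$ has $\|\cdot\|_{-,d/k}$ norm at most $C\cN_\Box^{k/d}$.

Let $(X_s)$ be the continuous time walk on $\T$ with generator $\Delta_\eps$. Define a measure on paths from $u$ to $v$ by
\[
\int\Psi\,d\mu_{uv}=\eps^{-2}\,\mathrm E_u\int_0^\infty e^{-s}\,1_{X_s=v}\,\Psi(X|_{[0,s]})\,ds .
\]
Let $T_\gamma(U)$ be the time that the path $\gamma$ spends in $U$, and let $\ell_\gamma(u)=\eps^{-2}T_\gamma(\{u\})$.

\begin{prop}[Random walk representation \cite{BFS82,Dyn84}]\label{prop:rw}
For a scalar free field $\chi$ and bounded measurable $\Psi$,
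\[
\E\big[\chi(u_1)\cdots\chi(u_{2k})\Psi(\chi^2)\big]=\sum_{\text{pairings}}\int\prod_{\{i,j\}}\mu_{u_iu_j}(d\gamma_{ij})\;\E\Psi\Big(\chi^2+2\sum\ell_{\gamma_{ij}}\Big).
\]
\end{prop}

Applying this to each component of $\phi$ gives, for $v_i\in\R^N$,
\begin{equation}\label{eq:rw}
\Big\la\prod_iv_i\cdot\phi(u_i)\Big\ra=\sum_{\text{pairings}}\int\prod_{\{i,j\}}(v_i\cdot v_j)\,\mu_{u_iu_j}(d\gamma_{ij})\;\big\la e^{-I(\sum\ell_{\gamma_{ij}})}\big\ra ,
\end{equation}
where $I(\ell)=\int[P_N(|\phi|^2+2\ell)-P_N(|\phi|^2)]$. When the $v_i$ are coordinate vectors, every term is non-negative.

\section{Exponential decay}\label{sec:peierls}

\subsection{Moment and contour bounds}

Let $\chi$ be a scalar free field independent of $\phi$, with expectation $\E_\chi$. Define
\[
Q(\Box)=\int_\Box\phi^1\phi^2,\qquad W_\Box=\int_\Box\big[P_{N+1}(|\phi|^2+\chi^2)-P_N(|\phi|^2)\big].
\]

\begin{prop}\label{prop:moments}
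For every set $\cU$ of blocks and every $p\geq1$,
\[
\Big\la\prod_{\Box\in\cU}\cN_\Box^{\,p}\Big\ra\leq(pK)^{p|\cU|},\qquad
\Big\la\E_\chi\prod_{\Box\in\cU}e^{-4W_\Box}\Big\ra\leq e^{K|\cU|}.
\]
\end{prop}
\begin{proof}
See Section \ref{sec:chess}.
\end{proof}

In particular, $\phi(\Box)$ has bounded moments of all orders. By the positivity in \eqref{eq:rw}, so does every local polynomial.

\begin{prop}\label{prop:contour}
There exists $K$ such that the following holds for $L=16^{2n}$, with $n\geq K$ an integer, and $\Lambda\geq16L$. Let $\Box_1,\dots,\Box_k$ be blocks at mutual distances at least $4L$. Let $\Psi$ depend only on the field at distance at least $2L$ from all of them. Then
\[
\Big|\Big\la\Psi\prod_{i=1}^kQ(\Box_i)\Big\ra\Big|\leq\la\Psi^2\ra^{1/2}L^{-4k}.
\]
\end{prop}
\begin{proof}
See Section \ref{sec:proofcontour}.
\end{proof}

\subsection{Slow and fast squares}

Fix blocks $\Box,\Box'$ and an even number $p\geq0$ of further blocks, not necessarily distinct. We call these $p+2$ blocks the \emph{sources}. Let $\Theta$ be the product of $\phi^1(\cdot)$ over the $p$ further blocks, and set
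\[
\mu=\int_\Box\int_{\Box'}\mu_{uv}\,du\,dv,\qquad w(\gamma)=\big\la\Theta\,e^{-I(\ell_\gamma)}\big\ra .
\]
The measure $\mu$ has mass at most $1$. By Proposition \ref{prop:rw}, $w\geq0$, and $\int w\,d\mu$ is the total weight of those pairings in $\la\phi^1(\Box)\phi^1(\Box')\Theta\ra$ that join the first two factors.

\begin{lem}\label{lem:switch}
Let $\Box_1,\dots,\Box_k$ be distinct blocks. Put $b=1$ if $k$ is even and $b=2$ otherwise. Then
\[
\int w(\gamma)\prod_{i=1}^kT_\gamma(\Box_i)\,\mu(d\gamma)\leq\Big\la\Theta\,\phi^1(\Box)\phi^b(\Box')\prod_{i=1}^kQ(\Box_i)\Big\ra .
\]
\end{lem}
\begin{proof}
Write the product as an integral over $k$ times, and cut $\gamma$ at these times. By the Markov property, the left side becomes a sum, over the $k!$ orderings of the blocks, of integrals over chains of $k+1$ paths. Colour the paths of a chain $1,2,1,\dots$ in order. One path of each colour ends at each cut point, and the last path has colour $b$. Each ordering, together with a pairing of the factors of $\Theta$, therefore gives a different term in the expansion \eqref{eq:rw} of the right side. The other terms are non-negative.
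\end{proof}

Changes of colour of this kind are familiar from loop representations of spin systems; see for example \cite{BU20}.

\begin{lem}\label{lem:L2}
If $U$ is the union of a set $\cU$ of blocks, then $\int w^2\,1_{\gamma\subset U}\,d\mu\leq C_pe^{K|\cU|}$.
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality, $w(\gamma)^2\leq C_p\la e^{-2I(\ell_\gamma)}\ra$. Fix $\phi$ and regard $W=\sum_{\cU}W_\Box$ as a function of $\chi^2$. It is bounded below. If $\gamma\subset U$, then \eqref{eq:wick} gives $I(\ell_\gamma)=\E_\chi W(\chi^2+2\ell_\gamma)$. By Jensen's inequality and Proposition \ref{prop:rw},
\[
\int1_{\gamma\subset U}\,e^{-2I(\ell_\gamma)}d\mu\leq\int\E_\chi e^{-2W(\chi^2+2\ell_\gamma)}d\mu
=\E_\chi\big[\chi(\Box)\chi(\Box')e^{-2W}\big]\leq C\big(\E_\chi e^{-4W}\big)^{1/2}.
\]
Now average over $\phi$ and use Proposition \ref{prop:moments}.
\end{proof}

Tile $\T$ by \emph{squares} of side $L$. For a square $B$, let $B^+$ be the union of $B$ and its eight neighbours. Given $t>0$, a square $B$ visited by $\gamma$ is \emph{slow} if $T_\gamma(B^+)\geq t$, and \emph{fast} otherwise.

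\begin{lem}\label{lem:fast}
Let $\eps\leq4t/L$. Suppose that $B_1^+,\dots,B_k^+$ are disjoint and do not meet $\Box'$. Then
\[
\mu(B_1,\dots,B_k\text{ are visited and fast})\leq\big(4e^{-L^2/(8t)}\big)^k .
\]
\end{lem}
\begin{proof}
For $\alpha\eps\leq1$ we have $2\eps^{-2}(\cosh\alpha\eps-1)\leq2\alpha^2$. By the exponential martingale inequality, the walk travels a distance $L$ within time $t$ with probability at most $4e^{-\alpha L+2\alpha^2t}$. Take $\alpha=L/(4t)$.

A path in the event ends outside every $B_i^+$. So it leaves $B_i^+$ within time $t$ of first hitting $B_i$, and does so before hitting any further $B_j$. Apply the strong Markov property at the successive first hitting times.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

We first show that, for a suitable $L\leq e^K$ independent of $p$ and for all small $\eps$,
\begin{equation}\label{eq:path}
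\int w\,d\mu\leq C_p\,e^{-\operatorname{dist}(\Box,\Box')/L}.
\end{equation}
If $\Lambda<16L$, this follows from the moment bounds. So assume $\Lambda\geq16L$.

The squares visited by $\gamma$ form a connected set $\mathcal S$ that contains the square of $\Box$. Its size $s$ is at least $\operatorname{dist}(\Box,\Box')/L$, and there are at most $C^s$ such sets of size $s$. Discard the squares within distance $10L$ of a source. Sort the others according to whether they are slow or fast, and according to their position modulo $16L$. This gives $512$ classes. Hence $\mathcal S$ contains
\[
k=\max\big(0,\lfloor s/512-C(p+2)\rfloor\big)
\]
squares $B_1,\dots,B_k$, far from the sources and at mutual distances at least $15L$, that are all slow or all fast. We count $k=0$ as the fast case. Given $\mathcal S$, there are at most $2^s$ choices of these squares.

In the slow case, $1\leq t^{-k}\prod_iT_\gamma(B_i^+)$. Split each $B_i^+$ into its $9L^2$ blocks. By Lemma \ref{lem:switch} and Proposition \ref{prop:contour}, the contribution to $\int w\,d\mu$ is at most
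\[
C_p\,(9L^2/t)^kL^{-4k}.
\]
In the fast case, the Cauchy--Schwarz inequality and Lemmas \ref{lem:L2} and \ref{lem:fast} bound the contribution by
\[
C_p\,e^{KL^2s}\big(4e^{-L^2/(8t)}\big)^{k/2}.
\]

With this value of $K$, take $t=10^{-5}/K$. Then take $L\geq9/t$ as in Proposition \ref{prop:contour}, and $\eps_0=4t/L$. Both contributions are now at most $C_pL^{-s/512}$, where the new $C_p$ may depend on $L$. If $L$ also exceeds a large absolute constant, summing over the choices gives at most $C_pe^{-s}$ for each $s$. This proves \eqref{eq:path}, and all the conditions on $L$ can be met with $L\leq e^K$.

It suffices to prove the theorem for monomials $F$ and $G$. For $g\in O(N)$, expand $\la F(g\phi)G_x(\phi)\ra$ by \eqref{eq:rw}. The pairings that join no factor of $F$ to a factor of $G_x$ contribute an amount independent of $g$. In each other pairing, bound the test functions by multiples of sums of indicators of blocks. Then apply \eqref{eq:path} to a pair that joins $F$ to $G_x$. We obtain
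\[
\big|\la F(\phi)G_x(\phi)\ra-\la F(g\phi)G_x(\phi)\ra\big|\leq C_{F,G}\,e^{-|x|/L}.
\]
Average over $g$, and note that $\la\bar FG_x\ra=\la\bar F\bar G_x\ra$. This proves the theorem with $m=1/L$. \qed

\section{Local rotations}\label{sec:rot}

Let $SO(3)$ act on the first three components of $\phi$, with standard generators $\tau^1,\tau^2,\tau^3$. We identify vector fields with first order differential operators. In this section $x,y,z$ denote points of the unit lattice $\Z_\Lambda^2$. Let $\cN_x^*$ be the sum of $\cN_\Box$ over the blocks within distance $20$ of $x$.

\subsection{Renormalised generators}

\begin{lem}\label{lem:gen}
There are linear vector fields $D^a_x$, and polynomials $J^a_{xy}=-J^a_{yx}$ indexed by pairs with $|x-y|=1$, with the following properties. Write $D^a_f=\sum_xf(x)D^a_x$.
\begin{enumerate}
\item[(i)] $D_x^a$ is the vector field $\phi\mapsto\tau^aT_x\phi$, where $T_x$ is a scalar operator whose kernel is supported within distance $5$ of $x$. If $f$ equals $c$ within distance $10$ of $u$, then $\sum_xf(x)(T_x\phi)(u)=c\,\phi(u)$. In particular $D^a_1$, with $f\equiv1$, generates global rotations.
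\item[(ii)] $j^a_x:=D^a_xS=\sum_yJ^a_{xy}$.
\item[(iii)] $D_1^aJ^a_{xy}=0$. If $\{a,b,c\}=\{1,2,3\}$, then $D^a_1J^b_{xy}=\pm J^c_{xy}$, with a sign depending only on $a,b$.
\item[(iv)] $J^b_{xy}$ depends only on the field within distance $5$ of $x$, and $|D^a_zJ^b_{xy}|\leq K\cN_x^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta_x=\vartheta(\cdot-x)$ be a smooth partition of unity, with $\vartheta$ supported in $(-\frac34,\frac34)^2$. Put
\[
M_{xy}=\tfrac12(\vartheta_yH\vartheta_x-\vartheta_xH\vartheta_y).
\]
This vanishes unless $|x-y|=1$, and then its kernel is supported within distance $1$ of the midpoint of $x$ and $y$. In terms of forward and backward difference quotients,
\[
M_{xy}f=\sum_{i=1}^2\big[m_i\nabla^+_if+\nabla_i^-(m_if)\big],
\]
where the $m_i$ and their derivatives are bounded uniformly in $\eps$. So $M_{xy}$ is bounded from $H^{k+1}$ to $H^k$ for each integer $k$. The same holds for the commutator of $H$ with a smooth cutoff function.

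Let $\zeta$ be a smooth cutoff equal to $1$ within distance $3$ of the midpoint and supported within distance $4$. Let $\zeta'$ be another one, with radii $1$ and $2$. Define
\[
Y_{xy}=\zeta H^{-1}M_{xy},\qquad Y'_{xy}=M_{xy}-HY_{xy}.
\]
Since $\zeta M_{xy}=\zeta'M_{xy}=M_{xy}$ and $[H,\zeta]\zeta'=0$,
\[
Y'_{xy}=-[H,\zeta]H^{-1}\zeta'M_{xy}=[H,\zeta]H^{-1}[H,\zeta']H^{-1}M_{xy}.
\]
Thus $Y_{xy}$ and $Y'_{xy}$ are bounded from $H^{-1}$ to $L^2$ and from $L^2$ to $H^1$. Both change sign when $x$ and $y$ are exchanged. With $V'$ the $L^2$ gradient of $V$, set
\[
T_x=\vartheta_x-\sum_yY_{xy},\qquad J^a_{xy}=(\phi,Y'_{xy}\tau^a\phi)-(V'(\phi),Y_{xy}\tau^a\phi).
\]

Property (i) follows from $\sum_{x,y}f(x)Y_{xy}=\frac12\sum_{x,y}(f(x)-f(y))Y_{xy}$.

For (ii), note that $V$ is invariant under pointwise rotations. The derivative of $S$ along $\tau^a\vartheta_x\phi$ is therefore $\sum_y(\phi,\vartheta_yH\vartheta_x\tau^a\phi)$. Since $\tau^a$ is antisymmetric, this equals $\sum_y(\phi,M_{xy}\tau^a\phi)$. The derivative along $\tau^aY_{xy}\phi$ is $(H\phi+V',Y_{xy}\tau^a\phi)$. Subtracting gives (ii).

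Replacing $\phi$ by $g\phi$ in $J^b_{xy}$ has the same effect as replacing $\tau^b$ by $g^{-1}\tau^bg$. This gives (iii).

For (iv), we may assume $|z-x|\leq10$. Write $\tau^aT_z\phi=\eta=\eta_1+\eta_2$, with $\eta_1=\vartheta_z\tau^a\phi$. The derivative of $V'$ along $\eta_1$ is $\vartheta_z\tau^aV'$. Dropping the indices $xy$,
\[
D^a_zJ^b=(\eta,Y'\tau^b\phi)+(\phi,Y'\tau^b\eta)-(V',Y\tau^b\eta)-(\vartheta_z\tau^aV'+V''\eta_2,\,Y\tau^b\phi).
\]
By Lemmas \ref{lem:norms} and \ref{lem:smoothing}, on each relevant block the following are at most $C(\cN_x^*)^{1/d}$: the $\|\cdot\|_{-,d}$ norms of $\phi$ and $\eta$, and the $\|\cdot\|_{+,d}$ norms of $\eta_2$, $Y\phi$, $Y'\phi$, $Y\eta$, and $Y'\eta$. The entries of $V'$ and $V''$ are Wick polynomials of degrees $d-1$ and $d-2$, with coefficients at most $K$. So each term is a product of total degree at most $d$, with at most one factor of negative regularity. Lemma \ref{lem:norms}(a) bounds it by $K\cN_x^*$.
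\end{proof}

For a function $A$ on pairs with $|x-y|=1$, put $J^a(A)=\frac12\sum A(x,y)J^a_{xy}$ and $(fA)(x,y)=f(x)A(x,y)$. With $\nabla f(x,y)=f(x)-f(y)$, we have $j^a_f:=D^a_fS=J^a(\nabla f)$. Writing $f(z)=f(x)+(f(z)-f(x))$ and using (iii) and (iv) gives
\begin{equation}\label{eq:algebra}
\big|D^a_fJ^a(A)\big|+\big|D^a_fJ^b(A)\mp J^c(fA)\big|\leq K\operatorname{Lip}(f)\sum_{x,y}|A(x,y)|\,\cN_x^*
\end{equation}
whenever $\{a,b,c\}=\{1,2,3\}$.

\subsection{Twisting an annulus}\label{sec:annulus}

Let $R\geq2^{20}$ be an integer with $32R\leq\Lambda$. Let $\mathbb A=\{u\in\T:R<|u|<8R\}$, and fix a configuration $\xi$ outside $\mathbb A$. A point $(g,\varphi,g')$ of
\[
\Omega=SO(3)\times(\R^N)^{\mathbb A}\times SO(3)
\]
defines a field $\phi$, equal to $g\xi$ on $\{|u|\leq R\}$, to $\varphi$ on $\mathbb A$, and to $g'\xi$ on $\{|u|\geq8R\}$. In this subsection, $\mathbf E$ and $\|\cdot\|_p$ refer to the probability measure on $\Omega$ proportional to $e^{-S(\phi)}dg\,d\varphi\,dg'$. By global invariance, the density of $(g,g')$ has the form $\rho(g,g')=\pi(g'^{-1}g)$.

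\begin{prop}\label{prop:annulus}
For every $\xi$,
\[
\Big(\int_{SO(3)}|\pi-1|\Big)^2\leq\frac{K}{\log R}\,\mathbf E\,\mathcal Y,\qquad\text{where }\ \mathcal Y=R^{-2}\sum_{\Box\subset\mathbb A}\cN_\Box^2 .
\]
\end{prop}

Call $f$ \emph{admissible} if it is constant on $\{|x|\leq2R\}$ and on $\{|x|\geq7R\}$. By Lemma \ref{lem:gen}(i), $D^a_f$ then lifts to $\Omega$. It moves $g$ and $g'$ by left multiplication, at speeds given by the two constants. The lift preserves $dg\,d\varphi\,dg'$, because $\tau^a$ is traceless. Hence, for admissible $f,f'$ and smooth $\Psi$ that is polynomial in $\varphi$,
\begin{equation}\label{eq:ward}
\mathbf E[D^a_f\Psi]=\mathbf E[\Psi j^a_f],\qquad\mathbf E[D^1_fD^2_{f'}\Psi]=\mathbf E[\Psi\,O(f,f')],
\end{equation}
where $O(f,f')=j^1_fj^2_{f'}-D^2_{f'}j^1_f$.

\begin{lem}\label{lem:local}
Let $r\geq1$ and suppose that $\Pi=\{|x-i|\leq4r\}$ lies in $\{3R\leq|x|\leq6R\}$. Let $f,f'$ be supported in $\{|x-i|\leq3r\}$, bounded by $1$, and $1/r$-Lipschitz. Then
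\[
\|O(f,f')\|_2^2\leq Kr^{-2}\sum_{x\in\Pi}\mathbf E(\cN_x^*)^2 .
\]
\end{lem}
\begin{proof}
Let $\mathfrak n^2\geq1$ denote the right side. Take $K$ so large that the right side of \eqref{eq:algebra} has $L^2$ norm at most $\mathfrak n$ whenever the Lipschitz constant and $|A|$ are at most $1/r$ and $A$ is supported in $\Pi$. It suffices to prove the bound $C\mathfrak n^2$.

By \eqref{eq:ward}, $\mathbf E(j^1_f)^4=3\mathbf E[(j^1_f)^2D^1_fj^1_f]\leq3\mathfrak n\|j_f^1\|_4^2$. So $\|j^1_f\|_4^2\leq3\mathfrak n$, and likewise for $j^2_{f'}$. In particular $\|j^1_fj^2_{f'}\|_2\leq3\mathfrak n$.

Put $\Xi=J^3(f'\nabla f)$. By \eqref{eq:algebra}, up to errors of $L^2$ norm at most $\mathfrak n$,
\[
D^2_{f'}j^1_f=\pm\Xi,\qquad D^2_{f'}\Xi=\pm J^1(f'^2\nabla f).
\]
Two applications of \eqref{eq:ward} give
\begin{align*}
\mathbf E[\Xi\,D^2_{f'}j^1_f]&=\mathbf E[\Xi\,j^1_fj^2_{f'}]-\mathbf E[j^1_f\,D^2_{f'}\Xi],\\
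\big|\mathbf E[j^1_f\,J^1(f'^2\nabla f)]\big|&=\big|\mathbf E[D^1_fJ^1(f'^2\nabla f)]\big|\leq\mathfrak n .
\end{align*}
Therefore $\|\Xi\|_2^2\leq4\mathfrak n\|\Xi\|_2+\mathfrak n\sqrt{3\mathfrak n}+\mathfrak n$. Hence $\|\Xi\|_2\leq C\mathfrak n$, and so $\|D^2_{f'}j^1_f\|_2\leq C\mathfrak n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:annulus}]
We construct about $\log R$ orthogonal random variables of bounded size. All of them have the same conditional expectation given $(g,g')$, namely a derivative of $\log\rho$.

Let $\omega$ be $1/R$-Lipschitz, with $\omega=0$ on $\{|x|\leq4R\}$ and $\omega=1$ on $\{|x|\geq5R\}$. Let $r$ range over the powers of $128$ in $[128,R/100]$. For $i\in(r\Z/\Lambda\Z)^2$, let $\theta_i$ be the partition of unity by products of tent functions, with $\theta_i$ supported in $\{|x-i|\leq r\}$. Let $\tilde\theta_i$ take values in $[0,1]$, be $1/r$-Lipschitz, equal $1$ on $\{|x-i|\leq2r\}$, and vanish outside $\{|x-i|\leq3r\}$. Define
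\[
q_r(x,y)=\sum_i\theta_i(x)\tilde\theta_i(y),\qquad k_r(x,y)=\big(\omega(y)-\omega(x)\big)\big(1-q_r(x,y)\big).
\]
Then $q_r=1$ for $|x-y|\leq r$, and $q_r=0$ for $|x-y|>4r$. With $\omega_i=\omega-\omega(i)$,
\begin{equation}\label{eq:kernel}
k_r=1\otimes\omega-\omega\otimes1-\sum_i\big(\theta_i\otimes\omega_i\tilde\theta_i-\omega_i\theta_i\otimes\tilde\theta_i\big).
\end{equation}
We keep only those $i$ for which $\omega$ is not constant on $\{|x-i|\leq3r\}$, since the other terms vanish. All functions in \eqref{eq:kernel} are then admissible, and those in the sum are supported in $\{3R\leq|x|\leq6R\}$.

Let $\mathcal L_r$ and $O_r$ be obtained from \eqref{eq:kernel} by replacing each $f\otimes f'$ by $D^1_fD^2_{f'}$ and by $O(f,f')$, respectively. By \eqref{eq:ward},
\begin{equation}\label{eq:ward2}
\mathbf E[\mathcal L_r\Psi]=\mathbf E[\Psi O_r].
\end{equation}

\emph{Step 1: the conditional expectation.} Let $\Psi$ depend only on $(g,g')$. The sum over $i$ annihilates $\Psi$, so $\mathcal L_r\Psi=(D^1_1D^2_\omega-D^1_\omega D^2_1)\Psi$. On such functions, $D_1^a$ rotates $g$ and $g'$ together, while $D^a_\omega$ rotates only $g'$. Integrate by parts on $SO(3)^2$ and use $D^a_1\rho=0$. This gives
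\[
\mathbf E[\Psi O_r]=\int\Psi\,(D^2_\omega D^1_1-D^2_1D^1_\omega)\rho=-\int\Psi\,[D^2_1,D^1_\omega]\rho=\pm\int\Psi\,D^3_\omega\rho .
\]
Thus $\mathbf E[O_r\mid g,g']=\pm D^3_\omega\log\rho$, with a sign independent of $r$.

\emph{Step 2: orthogonality.} We have $D^2_yj^1_x=0$ unless $|x-y|\leq10$, and in that case $k_r(x,y)=0$. Also $\sum_xj^a_x=0$. Hence
\[
O_r=\sum_{x,y}k_r(x,y)\,j^1_xj^2_y=-\sum_{x,y}\big(\omega(y)-\omega(x)\big)q_r(x,y)\,j^1_xj^2_y .
\]
The last sum involves only pairs with $|x-y|\leq4r$. Let $r'\geq128r$. On functions of $\phi$ we have $\mathcal L_{r'}=\sum k_{r'}(x',y')D^1_{x'}D^2_{y'}$. The function $D^1_{x'}D^2_{y'}(j^1_xj^2_y)$ vanishes unless both $x'$ and $y'$ are within distance $20$ of $\{x,y\}$. In that case $|x'-y'|\leq4r+40\leq r'$, so $k_{r'}(x',y')=0$. Thus $\mathcal L_{r'}O_r=0$, and \eqref{eq:ward2} gives $\mathbf E[O_rO_{r'}]=0$.

\emph{Step 3: the size of $O_r$.} Since $O(1,\omega)=0$ and $O(\omega,1)=\pm j^3_\omega$,
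\[
O_r=\pm j^3_\omega-\sum_iO_{r,i},\qquad O_{r,i}=O(\theta_i,\omega_i\tilde\theta_i)-O(\omega_i\theta_i,\tilde\theta_i).
\]
By \eqref{eq:ward} and \eqref{eq:algebra}, $\mathbf E(j^3_\omega)^2=\mathbf E[D^3_\omega j^3_\omega]\leq K\,\mathbf E\mathcal Y$.

The functions $\omega_i\theta_i$ and $\omega_i\tilde\theta_i$ are bounded by $Cr/R$ and are $C/R$-Lipschitz. Lemma \ref{lem:local} therefore gives
\[
\|O_{r,i}\|_2^2\leq KR^{-2}\sum_{|x-i|\leq4r}\mathbf E(\cN_x^*)^2 .
\]
The variable $O_{r,i}$ depends only on the field within distance $4r$ of $i$. By \eqref{eq:ward}, it is orthogonal to $O_{r,i'}$ if $|i-i'|>8r$. Each $i$ thus interacts with a bounded number of $i'$, and summing gives $\|O_r\|_2^2\leq K\,\mathbf E\mathcal Y$.

\emph{Step 4: conclusion.} There are at least $C^{-1}\log R$ values of $r$. Average $O_r$ over them and condition on $(g,g')$. Steps 1--3 give
\[
\mathbf E(D^3_\omega\log\rho)^2\leq\frac K{\log R}\,\mathbf E\mathcal Y .
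\]
Permuting the indices cyclically gives the same bound for $D^1_\omega$ and $D^2_\omega$. These three fields form an orthonormal frame in the variable $g'$, so $\int|\nabla\sqrt\pi|^2$ obeys a bound of the same form. Finally, by the Poincar\'e inequality on $SO(3)$,
\[
\Big(\int|\pi-1|\Big)^2\leq4\int(\sqrt\pi-1)^2\leq8\Big(1-\Big(\int\sqrt\pi\Big)^2\Big)\leq C\int|\nabla\sqrt\pi|^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:contour}}\label{sec:proofcontour}

Around a corner of each $\Box_i$, place the $n$ annuli $\mathbb A_{i,l}$ with $R=16^l$, $n\leq l<2n$. They are disjoint and lie within distance $L/2$ of their centres. Their complement consists of an exterior region and, for each $i$, a central square and $n-1$ rings. We call these the \emph{rigid regions}.

Sample $\xi$ from the marginal of $\nu$ on the rigid regions. Given $\xi$, sample a rotation for each rigid region other than the exterior, together with a field on the annuli, with density proportional to $e^{-S(\phi)}$. Here $\phi$ is assembled as in Section \ref{sec:annulus}. Rotating a region preserves Lebesgue measure, so $\phi$ has law $\nu$.

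For an annulus, let $g$ and $g'$ be the rotations of the regions just inside and just outside it, with $g'=1$ for the exterior. Let $\varphi$ be the field on it. Change variables to $h=g'^{-1}g$ and $g'^{-1}\varphi$. Each site or edge term of $S$ is rotation invariant, and the regions are arranged in a tree. So the density factorises: given $\xi$, the pairs $(h,g'^{-1}\varphi)$ of different annuli are independent, and each has the same law as in Section \ref{sec:annulus}.

Let $\delta_{i,l}(\xi)\leq2$ be the value of $\int|\pi-1|$ for $\mathbb A_{i,l}$. Since $\mathcal Y_{i,l}$ is a function of $g'^{-1}\varphi$, conditional independence and Proposition \ref{prop:annulus} give
\begin{equation}\label{eq:deltas}
\Big\la\prod_{i,l}\delta_{i,l}^4\Big\ra\leq(K/n)^{nk}\Big\la\prod_{i,l}\mathcal Y_{i,l}\Big\ra\leq(K/n)^{nk}.
\end{equation}
For the last step, expand the product. Each term involves $nk$ distinct blocks, so Proposition \ref{prop:moments} applies.

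Let $\mathsf M_i(\phi)$ be the traceless part of the matrix $(\int_{\Box_i}\phi^a\phi^b)_{a,b\leq3}$. One of its entries is $Q(\Box_i)$. Wick ordering does not change a traceless part, so $|\mathsf M_i|\leq C\cN_{\Box_i}$. Let $\mathsf U$ be the representation of $SO(3)$ on traceless symmetric matrices. Then
\[
\mathsf M_i(\phi)=\mathsf U(h_{i,2n-1})\cdots\mathsf U(h_{i,n})\,\mathsf M_i(\xi).
\]
Since $\int\mathsf U(h)\,dh=0$, the conditional mean of $\mathsf U(h_{i,l})$ has norm at most $\delta_{i,l}$. The function $\Psi$ depends only on the exterior. Hence, by H\"older's inequality, Proposition \ref{prop:moments}, and \eqref{eq:deltas},
\[
\Big|\Big\la\Psi\prod_iQ(\Box_i)\Big\ra\Big|\leq\Big\la|\Psi|\prod_iC\cN_{\Box_i}\prod_{i,l}\delta_{i,l}\Big\ra\leq\la\Psi^2\ra^{1/2}K^k(K/n)^{nk/4}.
\]
If $n\geq16^{40}K$, then $(K/n)^{n/4}\leq L^{-5}$ and $K\leq L$. This finishes the proof. \qed

\section{Ultraviolet estimates}\label{sec:uv}

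We prove Proposition \ref{prop:moments} in the two steps used in \cite{CGW}.

\subsection{A variational bound on the free energy}

\begin{prop}\label{prop:free}
Let $X$ be a free field with $M\in\{N,N+1\}$ components. Let $\mathcal P$ be a polynomial of degree $d$ on $\R^M$ with coefficients at most $C\beta$ in modulus. Assume that its homogeneous part of degree $d$ satisfies $\mathcal P_d(\Phi)\geq|\Phi|^d/\beta$. Then there exist $K_0$ and $K$, both of the form $\beta^C$, such that
\[
\log\E\exp\Big(-\int\wick{\mathcal P(X)}+K_0^{-1}\sum_\Box\cN_\Box(X)\Big)\leq K\Lambda^2 .
\]
\end{prop}

\begin{proof}
Write $X=H^{-1/2}B_1$, with $B$ a standard Brownian motion in the finite dimensional space $L^2(\T;\R^M)$. The Bou\'e--Dupuis formula \cite{BD98} states that, for bounded measurable $\mathcal H$,
\[
-\log\E e^{-\mathcal H(X)}=\inf_v\E\Big[\mathcal H\Big(X+H^{-1/2}\int_0^1v_s\,ds\Big)+\frac12\int_0^1\|v_s\|_{L^2}^2\,ds\Big],
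\]
where $v$ ranges over progressively measurable drifts. It follows that
\begin{equation}\label{eq:bd}
-\log\E e^{-\mathcal H(X)}\geq\E\inf_z\Big[\mathcal H(X+z)+\tfrac12\|z\|_{H^1}^2\Big].
\end{equation}
By truncation, \eqref{eq:bd} extends to continuous $\mathcal H$ for which the infimum has an integrable lower bound.

Fix a block and put $\mathcal E_\Box=1+\|z\|_{L^d(\Box)}^d+\|z\|_{H^1(\Box)}^2$. Lemma \ref{lem:norms}(c) gives $\|z\|_{+,d}^d\leq C\mathcal E_\Box^{1+1/(4d)}$. Hence
\begin{equation}\label{eq:sub}
\|z\|_{+,d}^{\,s}\leq C\mathcal E_\Box^{1-1/(2d)}\qquad\text{for }0\leq s\leq d-1 .
\end{equation}

Expand $\wick{\mathcal P(X+z)}$ into Wick monomials in $X$ times monomials in $z$. The terms of degree $d$ in $X$ give $\wick{\mathcal P_d(X)}$. The terms without $X$ give $\int_\Box\mathcal P(z)\geq(2\beta)^{-1}\|z\|_{L^d(\Box)}^d-K$. By Lemma \ref{lem:norms}(a) and \eqref{eq:sub}, the integrals of all other terms are bounded by $K\cN_\Box(X)\mathcal E_\Box^{1-1/(2d)}$.

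Expand $\wick{(v\cdot(X+z))^k}$ in the same way, for $k<d$. The term without $X$ contributes at most $C\|z\|_{L^d(\Box)}^d$ to $\cN_\Box(X+z)$. The term of degree $i\geq1$ in $X$ contributes at most $C\cN_\Box(X)^{i/k}\|z\|_{+,d}^{d(k-i)/k}$. Since $d(k-i)/k\leq d-1$,
\[
\cN_\Box(X+z)\leq C\mathcal E_\Box+C\cN_\Box(X)\mathcal E_\Box^{1-1/(2d)}.
\]

Let $-\mathcal H$ be the exponent in the statement, with $K_0$ a large multiple of $\beta$. Summing over blocks and using Young's inequality gives, for all $z$,
\[
\mathcal H(X+z)+\tfrac12\|z\|_{H^1}^2\geq\int\wick{\mathcal P_d(X)}-K\sum_\Box\cN_\Box(X)^{2d}.
\]
The first term has mean zero, and Lemma \ref{lem:gauss} bounds the mean of the second. Now apply \eqref{eq:bd}.
\end{proof}

\subsection{Chessboard estimates and proof of Proposition \ref{prop:moments}}\label{sec:chess}

Consider reflections in the lines that bisect the edges between adjacent blocks. Under $\nu$, the two halves of the torus interact only through factors $\exp(\phi(u)\cdot\phi(u'))$, where $u'$ is the mirror image of $u$. So $\nu$ is reflection positive, and so is the joint law of $(\phi,\chi)$.

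The chessboard estimate \cite{FILS78} then states the following, for either measure. Let $f\geq0$ be a function of the field on a block that is invariant under the reflections of the block, and let $f_\Box$ be its translates. Then, for every set $\cU$ of blocks,
\[
\E\prod_{\Box\in\cU}f_\Box\leq\Big(\E\prod_{\text{all }\Box}f_\Box\Big)^{|\cU|/\Lambda^2}.
\]

Take $f_\Box=e^{\cN_\Box/K_0}$. Since $Z\geq1$, Proposition \ref{prop:free} with $\mathcal P=P(|\phi|^2)$ bounds the right side by $e^{K|\cU|}$. By Jensen's inequality,
\[
\Big\la\exp\sum_{\Box\in\cU}\frac{\cN_\Box}{KK_0}\Big\ra\leq e^{|\cU|}.
\]
The first estimate of Proposition \ref{prop:moments} follows, because $y^p\leq p^pe^y$ for $y\geq0$.

Next take $f_\Box=e^{-4W_\Box}$. With $\Phi=(\phi,\chi)$ we have $V+4\sum_\Box W_\Box=\int\wick{\mathcal P(\Phi)}$, where
\[
\mathcal P(\Phi)=4P(|\Phi|^2)-3P(|\phi|^2).
\]
This polynomial satisfies the hypotheses of Proposition \ref{prop:free}, which gives the second estimate. \qed

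\section{The mass gap}\label{sec:gap}

\begin{proof}[Proof of Theorem \ref{thm:full}]
We use the splitting of components behind the inequalities of \cite{Dun76,KPV76}; see also \cite{CC98}. Put $\psi=\phi^1+i\phi^2$. Put $\psi'=\phi^3$ if $N=3$, and $\psi'=\phi^3+i\phi^4$ if $N=4$. Given $r=|\psi|$ and $r'=|\psi'|$, the phases of $\psi$ form a ferromagnetic XY model with couplings $r(u)r(v)$. Those of $\psi'$ form an independent XY or Ising model.

In such a model, Ginibre's inequalities \cite{Gin70} state that the functions $\cos(\sum_un_u\theta_u)$, $n_u\in\Z$, have non-negative means and covariances. Their means therefore increase with the couplings. In particular, the mixed second derivatives in $r$ of the logarithm of the partition function are non-negative. The only interaction between $r$ and $r'$ is $\exp(-2\lambda\int r^2r'^2)$. So the density of $(r,-r')$ is log-supermodular, and by the FKG inequality \cite{FKG71} increasing functions of $(r,-r')$ are positively correlated.

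Write $\psi^+=\psi$ and $\psi^-=\bar\psi$. Let $\cC$ be the convex cone generated by the functions $\operatorname{Re}\prod_j\psi^{\pm}(f_j)$, with $f_j\geq0$ and arbitrary signs. Define $\cC'$ in the same way from $\psi'$. Let a hat denote conditional expectation given $(r,r')$. If $F\in\cC$, then $\hat F$ is a non-negative increasing function of $r$. For $F,G\in\cC$, both terms in
\begin{equation}\label{eq:cov}
\Cov(F,G)=\big\la\Cov(F,G\mid r,r')\big\ra+\Cov(\hat F,\hat G)
\end{equation}
are non-negative. The same holds on $\cC'$. For $F\in\cC$ and $G\in\cC'$, the first term vanishes and the second is non-positive.

Put $\eta=e^{-m|x|}$. Implicit constants below may depend on the observables. We claim that
\begin{equation}\label{eq:claim}
\Cov(F,G_x)=O(\eta)\qquad\text{for }F,G\in\cC\cup\cC'.
\end{equation}
If $F=\operatorname{Re}\prod_j\psi^\pm(f_j)$, then $\prod_j2\phi^1(f_j)-F\in\cC$. The analogous statement holds for $\cC'$ and $\phi^3$. By the signs just found and $O(N)$ symmetry, it suffices to bound $\Cov(U(\phi^1),U'_x(\phi^1))\geq0$ and $\Cov(U(\phi^1),U'_x(\phi^3))\leq0$. Here $U,U'$ are monomials in one component with non-negative test functions. The difference of these two covariances is
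\[
\big\la U(\phi^1)\,\big(U'_x(\phi^1)-U'_x(\phi^3)\big)\big\ra .
\]
The second factor has zero $O(N)$ average, so Theorem \ref{thm:main} gives \eqref{eq:claim}. Both terms of \eqref{eq:cov} are then $O(\eta)$ separately.

By Theorem \ref{thm:main}, it remains to treat $O(N)$-invariant polynomials. These are invariant under conjugation of $\psi$ and of $\psi'$. So they are linear combinations of products $FF'$ with $F\in\cC$ and $F'\in\cC'$. Take two such products $FF'$ and $GG'$, the second translated by $x$. Let $\Gamma,\Gamma'\geq0$ be the conditional covariances of $F,G$ and of $F',G'$. They have mean $O(\eta)$, and all the variables involved have bounded moments. By conditional independence and the Cauchy--Schwarz inequality,
\[
\la FF'GG'\ra=\big\la(\hat F\hat G+\Gamma)(\hat F'\hat G'+\Gamma')\big\ra=\la\hat F\hat F'\hat G\hat G'\ra+O(\eta^{1/2}).
\]

For $M\geq1$, the two functions $M(\hat F-\hat F')\pm(\hat F\wedge M)(\hat F'\wedge M)$ are increasing in $(r,-r')$. The same is true with $G$ in place of $F$. As in \cite{New80}, we apply the FKG inequality to the four resulting pairs. This bounds the covariance of the truncated products, in modulus, by
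\[
M^2\Cov(\hat F-\hat F',\hat G-\hat G')=O(M^2\eta).
\]
Removing the truncation costs $O(M^{-2})$ by the moment bounds. Take $M=\eta^{-1/4}$, and note that $\la FF'\ra=\la\hat F\hat F'\ra$. We obtain $\Cov(FF',GG')=O(\eta^{1/2})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
For smooth $f$ we have $|\phi(f)|\leq C\|f\|_{C^1}\sum\cN_\Box$, where the sum is over the blocks meeting the support of $f$. Proposition \ref{prop:moments} therefore gives tightness, and convergence of moments along convergent subsequences. Every limit is translation invariant, $O(N)$-invariant, and reflection positive. The estimates of Theorems \ref{thm:main} and \ref{thm:full} pass to the limit for smooth test functions.

The Osterwalder--Schrader construction \cite[Chapter 6]{GJ87} gives a Hilbert space in which the classes $[F]$ of local polynomials supported at positive times are dense. It also gives a self-adjoint $\mathbf H\geq0$ with $([F],e^{-t\mathbf H}[F])=\la F^{\rm ref}F_{(t,0)}\ra$ for real $F$, where $F^{\rm ref}$ is the time reflection of $F$. The projection onto invariant vectors sends $[F]$ to $[\bar F]$. If $\bar F=0$, then $([F],e^{-t\mathbf H}[F])\leq C_Fe^{-mt}$. The spectral measure of $[F]$ is therefore supported in $[m,\infty)$, and the first claim follows by density. The second follows in the same way from Theorem \ref{thm:full}, applied to $F$ with $\la F\ra=0$.
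\end{proof}

\appendix
\section{Analytic toolbox}\label{app}

The space $H^k$ on $\T$ has norm $\|(1-\Delta_\eps)^{k/2}f\|_{L^2}$. The norm of $H^1(\Box)$ uses only the edges inside $\Box$. In this appendix, $\|\cdot\|_p$ is the norm of $L^p(\Box)$ and $p'$ is the conjugate exponent. For $\eps\leq2^{-j}\leq1$, let $E_j$ be the operator of averaging over the dyadic subsquares of $\Box$ of side $2^{-j}$, and put $E_{-1}=0$. With $\kappa=d^{-3}$, define
\[
\|g\|_{+,p}=\|g\|_p+\sup_{j\geq0}2^{\kappa j}\|g-E_jg\|_p,\qquad
\|f\|_{-,p}=\sup\Big\{\Big|\int_\Box fg\Big|:\|g\|_{+,p'}\leq1\Big\}.
\]
Both norms increase with $p$, and $|\int_\Box f|\leq\|f\|_{-,p}\leq\|f\|_p$.

\begin{lem}\label{lem:norms}
Let $1/s=1/p+1/q\leq1$ and $\theta=\kappa d/2$. Then:
\begin{enumerate}
\item[(a)] $\|gh\|_{\pm,s}\leq C\|g\|_{\pm,p}\|h\|_{+,q}$;
\item[(b)] $C^{-1}\sup_j2^{-\kappa j}\|E_jf\|_p\leq\|f\|_{-,p}\leq C\sum_j2^{-\kappa j}\|E_jf\|_p$;
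\item[(c)] $\|g\|_{+,d}\leq C\|g\|_d^{1-\theta}\|g\|_{H^1(\Box)}^{\theta}$ and $\|g\|_d\leq C\|g\|_2^{2/d}\|g\|_{H^1(\Box)}^{1-2/d}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) with the plus sign, use $\|gh-E_j(gh)\|_s\leq2\|gh-E_jg\,E_jh\|_s$ and H\"older's inequality. The minus sign follows by duality.

The lower bound in (b) follows from $\|E_jg\|_{+,p'}\leq C2^{\kappa j}\|g\|_{p'}$. The upper bound follows from $\int fg=\sum_j\int E_jf\,(E_j-E_{j-1})g$.

For (c), the Sobolev--Poincar\'e inequality on each dyadic square gives $\|g-E_jg\|_d\leq C2^{-2j/d}\|\nabla g\|_2$. Interpolating with $\|g-E_jg\|_d\leq2\|g\|_d$ gives the first bound. For the second, add $\|E_jg\|_d\leq2^{j(1-2/d)}\|g\|_2$ and optimise over $j$.
\end{proof}

\begin{lem}\label{lem:smoothing}
Let $Y$ be bounded from $H^{-1}$ to $L^2$ and from $L^2$ to $H^1$, with norms at most $C$. If $f$ is supported in a block $\Box'$, then on every block $\|Yf\|_{+,d}\leq C\|f\|_{-,d}$, where the last norm is taken on $\Box'$.
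\end{lem}
\begin{proof}
Let $f_j=(E_j-E_{j-1})f$. By the Poincar\'e inequality and duality, $\|f_j\|_{H^{-1}}\leq C2^{-j}\|f_j\|_2$. So $\|Yf_j\|_2\leq C2^{-j}\|f_j\|_2$ and $\|Yf_j\|_{H^1}\leq C\|f_j\|_2$. Parts (c) and (b) of Lemma \ref{lem:norms} give
\[
\|Yf_j\|_{+,d}\leq C2^{-j(2/d-\kappa)}\|f_j\|_2\leq C2^{-j(2/d-2\kappa)}\|f\|_{-,d},
\]
which is summable in $j$.
\end{proof}

\begin{lem}\label{lem:gauss}
For a free field $X$ with at most $N+1$ components, $\E\,\cN_\Box(X)^{2d}\leq C$.
\end{lem}
\begin{proof}
The covariance of a component at sites $u,v$ lies between $0$ and $C+C\log_+\big(1/(\eps+|u-v|)\big)$. If $f$ is a Wick monomial of degree $k$ in $X$, then $E_jf(u)$ therefore has variance at most $C(1+j)^k$. By hypercontractivity, its moment of order $p$ is at most $C_p(1+j)^{kp/2}$. Now use Lemma \ref{lem:norms}(b).
\end{proof}

\end{document}
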